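\documentclass[12pt]{amsart}

\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{plain}
\newtheorem{theorem}{\sc Theorem}[section]
\newtheorem{lemma}[theorem]{\sc Lemma}
\newtheorem{corollary}[theorem]{\sc Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{\sc Remark}
\numberwithin{equation}{section}

\newcommand{\R}{{\mathbf R}}
\newcommand{\Z}{{\mathbf Z}}
\newcommand{\T}{{\mathbf T}}
\newcommand{\cP}{{\mathcal P}}
\newcommand{\cS}{{\mathcal S}}
\newcommand{\supp}{\operatorname{supp}}

\title[Vinogradov's mean value theorem without loss]
{Vinogradov's mean value theorem without $\varepsilon$-loss
below the critical exponent}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The $\varepsilon$-loss is removed from the $\ell^qL^p$ decoupling inequality
for the moment curve in $\R^k$ when $q>2$ and $2\le p<k(k+1)$, and from the
subcritical $\ell^pL^p$ decoupling inequality for Parsell--Vinogradov manifolds.
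As an application, Vinogradov's mean value $J_{s,k}(X)$ is shown to have the
exact order $X^s$ for every real $s$ with $0<s<k(k+1)/2$.
\end{abstract}

\maketitle

\section{Introduction}

For integers $k\ge2$, $X\ge1$ and a real number $s>0$, Vinogradov's mean value is
\[
J_{s,k}(X)=\int_{[0,1]^k}\Big|\sum_{m=1}^X e(y_1m+\dots+y_km^k)\Big|^{2s}dy,
\qquad e(t)=e^{2\pi it}.
\]
When $s$ is an integer, it counts the pairs of $s$-tuples in $\{1,\dots,X\}$
whose first $k$ power sums agree. The main conjecture
\[
J_{s,k}(X)\le C_\varepsilon X^\varepsilon\big(X^s+X^{2s-k(k+1)/2}\big)
\]
was proved by Wooley \cite{W1} for $k=3$ and by Bourgain--Demeter--Guth
\cite{BDG} in general. Another proof is given in \cite{W2}.

Above the critical exponent $s=k(k+1)/2$, the circle method removes the factor
$X^\varepsilon$ (see \cite{W2}). Below it the diagonal solutions are expected to
dominate, and much less is known. The bound $J_{s,k}(X)\lesssim X^s$ follows from
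Newton's identities for $s\le k$, and Vaughan--Wooley \cite{VW} proved it for
$s=k+1$, $k\ge3$. To our knowledge it has remained open for
$k+1<s<k(k+1)/2$, the first integer case being $s=5$, $k=3$.

We study this question through decoupling, and in any number $d\ge1$ of
variables. Let
\[
\Phi(t)=(t^\alpha)_{1\le|\alpha|\le k}\in\R^n,\qquad t\in\R^d,\qquad
n=\binom{d+k}{k}-1,
\]
and let $\cP_N$ be the set of dyadic cubes of side $2^{-N}$ in $[0,1]^d$.
For a dyadic cube $\theta=a_\theta+\delta_\theta[0,1]^d$, let $A_\theta$ be the
affine map of $\R^n$ with $A_\theta\Phi(t)=\Phi(a_\theta+\delta_\theta t)$, and
let
\[
U_\theta=A_\theta([-1,1]^n).
\]
We ask for which $p,q,\gamma$ the inequality
\begin{equation}\label{DEC}
\Big\|\sum_{\theta\in\cP_N}f_\theta\Big\|_{L^p}
\le C\,2^{N\gamma}\Big(\sum_{\theta\in\cP_N}\|f_\theta\|_{L^p}^q\Big)^{1/q}
\end{equation}
holds for all $N\ge0$ and all $f_\theta\in\cS(\R^n)$ with
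$\supp\widehat{f_\theta}\subset U_\theta$, with $C$ independent of $N$.
Let us define the indices
\[
K_j=\frac{jk}{j+1}\binom{k+j}{j},\qquad
p_{d,k}=\min_{d/2<j\le d}\frac{2(K_j+j-d)}{2j-d}.
\]
Here $K_j$ is the sum of the degrees of all monomials of degree at most $k$ in
$j$ variables. We have $p_{1,k}=k(k+1)$, and $p_{d,k}>4$ because
$K_j\ge j(j+2)$. The following is known.

\begin{theorem}[Bourgain--Demeter--Guth \cite{BDG}, Guo--Zhang \cite{GZ}]
\label{KNOWN}
Let $d\ge1$ and $k\ge2$.
\begin{enumerate}
\item[$(1)$] If $d=1$, $p=k(k+1)$ and $q=2$, then \eqref{DEC} holds for every
$\gamma>0$.
\item[$(2)$] If $p=q=p_{d,k}$, then \eqref{DEC} holds for every
$\gamma>d(1/2-1/q)$.
\end{enumerate}
\end{theorem}

The formulation with parallelepipeds is that of \cite{GLYZ} and \cite{GZK}, and
the case $k=2$ of (1) is due to Bourgain--Demeter \cite{BD}.
Interpolation carries Theorem \ref{KNOWN} to smaller $p$, but always with a
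strict inequality for $\gamma$. Our main results show that equality is allowed.

\begin{theorem}\label{MAIN}
Let $d\ge1$, $k\ge2$, $1\le p<\infty$ and $p\ne p_{d,k}$. Suppose that one of the
following conditions is satisfied$:$
\begin{enumerate}
\item[$(1)$] $d=1$ and $2<q\le\infty;$
\item[$(2)$] $d\ge2$ and $\max(2,p)\le q\le\infty$.
\end{enumerate}
Then \eqref{DEC} holds with $\gamma=d(1/2-1/q)$ if and only if $2\le p<p_{d,k}$.
It never holds with a smaller $\gamma$.
\end{theorem}

\begin{theorem}\label{VMVT}
Let $d\ge1$, $k\ge2$ and $0<2s<p_{d,k}$. Then
\[
\int_{[0,1]^n}\Big|\sum_{m\in\{1,\dots,X\}^d}e(y\cdot\Phi(m))\Big|^{2s}dy
\approx X^{sd}
\]
for all integers $X\ge1$, with constants depending only on $d,k,s$. In
particular,
\[
J_{s,k}(X)\approx X^s\qquad\text{for all}\quad 0<s<\frac{k(k+1)}2.
\]
\end{theorem}

The critical exponent cannot be included in general, since
$J_{3,2}(X)\approx X^3\log X$ (see \cite{BB}). For $d\ge2$ the integral in
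Theorem \ref{VMVT} counts the solutions of the Parsell--Vinogradov system, and
Theorem \ref{VMVT} removes the factor $X^\varepsilon$ from the bound of \cite{GZ}
in the whole open range where the term $X^{sd}$ dominates.

The closest earlier work concerns the parabola, $(d,k)=(1,2)$.
Guth--Maldague--Wang \cite{GMW} reduced the loss there to a power of a logarithm,
and sharper estimates are the subject of the recent preprints \cite{DFGGL},
\cite{LY}, \cite{Par}. We claim no novelty for this case, and we do not use these
results.

A similar question arises in the work of Kobayashi--Sugimoto \cite{KS} on modulation spaces
$M^{p,q}_s$. Comparison with Besov spaces decides the inclusion
$M^{p,q}_s\hookrightarrow L^p$ except for one critical value of $s$. They settled
that value by interpolating estimates which have no loss, and by testing on
separated modulated bumps. The right-hand side of \eqref{DEC} is a norm of the
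same kind, with $\gamma$ in the role of $s$, and we use such bumps in Section 4.

The saving which pays for the $\varepsilon$-loss comes from a version of the
inclusion $M^{r,r'}\hookrightarrow L^r$ for $r\ge2$. We apply Theorem
\ref{KNOWN} only once, to a fixed large number $L$ of cubes, at the cost
$L^\varepsilon$. For subcritical $p$, this step can be efficient only if the
square function of the $L$ pieces is nearly as large as the triangle inequality
permits. But each dyadic frequency shell of the square function splits into almost
disjoint boxes, so the inclusion applies to it and saves a power of $L$. The idea
of splitting a square function by frequency is taken from the high--low method
of \cite{GMW}.

Section 2 contains the notation and some elementary lemmas. The two halves of
Theorem \ref{MAIN} are proved in Sections 3 and 4. In Section 5 we deduce Theorem
\ref{VMVT}, a version for dense sets of integers, and an almost everywhere bound
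for Weyl sums.

\section{Preliminaries}

\subsection{Basic notation}
We use the Fourier transform $\widehat f(\xi)=\int f(x)e^{-ix\cdot\xi}dx$, and
$m(D)$ is the Fourier multiplier with symbol $m$. We put $\T=\R/\Z$ and
$1/r+1/r'=1$. The constants in $\lesssim$, $\approx$ and $O(\cdot)$ may depend on
$d$, $k$ and the exponents. They never depend on the scales or on the functions.

For $v,w\in\R^d$ we write $v\otimes w=(v_aw_b)_{a,b}$ and
$v\odot w=v\otimes w+w\otimes v$. In the Hilbert--Schmidt norm,
\begin{equation}\label{SYM}
|v\odot w|^2=2|v|^2|w|^2+2(v\cdot w)^2\ge|v|^2|w|^2 .
\end{equation}

\subsection{Moment manifolds}
For a dyadic cube $\tau=a+\delta[0,1]^d\subset[0,1]^d$, the binomial theorem gives
\begin{equation}\label{AFF}
(A_\tau u)_\alpha=\sum_{\beta\le\alpha}\binom\alpha\beta
a^{\alpha-\beta}\delta^{|\beta|}u_\beta,\qquad u_0=1 .
\end{equation}
If $u\in[-1,1]^n$, then
$|(A_\tau u)_\alpha|\le\prod_{i}(a_i+\delta)^{\alpha_i}\le1$. Thus
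$U_\tau\subset[-1,1]^n$. If $\sigma\in\cP_i$, $\theta\in\cP_N$ and
$\theta\subset\sigma$, then $A_\theta=A_\sigma A_{\theta'}$ for a unique
$\theta'\in\cP_{N-i}$. Hence
\begin{equation}\label{NEST}
U_\theta=A_\sigma(U_{\theta'})\subset U_\sigma .
\end{equation}

We also need the larger parallelepipeds $V_\tau=A_\tau([-2,2]^n)$. Fix
$\chi\in C_c^\infty((-2,2)^n)$ with $\chi=1$ on $[-1,1]^n$. Let $P_\tau$ be the
Fourier multiplier with symbol $\chi\circ A_\tau^{-1}$, and let $\kappa_\tau$ be
the absolute value of its convolution kernel. The norm $\|\kappa_\tau\|_{L^1}$
does not depend on $\tau$, so the Cauchy--Schwarz inequality gives
\begin{equation}\label{CS}
|P_\tau F|^2\lesssim\kappa_\tau*|F|^2 .
\end{equation}

\begin{remark}\label{DILATE}
The constants in the definition of the parallelepipeds play no role in Theorem
\ref{KNOWN}. In particular, it holds with $V_\theta$ in place of $U_\theta$.
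Indeed, for $R\ge1$ the set $A_\theta([-R,R]^n)$ lies in the parallelepiped with
the same base point $a_\theta$ and scale $R\delta_\theta$. It therefore suffices
to split $\cP_N$ into $O_R(1)$ families whose base points lie on translates of a
coarser grid, and to use affine invariance.
\end{remark}

For $\xi\in\R^n$, let $\xi'=(\xi_{e_a})_a\in\R^d$ be the vector of coordinates of
degree one, and let $\xi''=(\xi_{e_a+e_b})_{a,b}$ be the symmetric matrix of
coordinates of degree two. If $\xi=A_\tau u$, then \eqref{AFF} gives
$\xi'=a_\tau+\delta_\tau u'$ and
$\xi''-\xi'\otimes\xi'=\delta_\tau^2(u''-u'\otimes u')$. Hence
\begin{equation}\label{GEOM}
\xi'=a_\tau+O(\delta_\tau),\qquad
\xi''=\xi'\otimes\xi'+O(\delta_\tau^2)\qquad(\xi\in V_\tau).
\end{equation}

\subsection{Orthogonality}
The first lemma is the inclusion $M^{r,r'}\hookrightarrow L^r$ of
\cite[Theorem 1.4]{KS} for a general covering. Compare also \cite{TVV}.

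\begin{lemma}\label{INCLUSION}
Let $2\le r\le\infty$. Let $m_\nu$ be finitely many Fourier transforms of measures
of total variation at most $C_0$, and suppose that no point lies in more than
$C_0$ of their supports. Then
\[
\Big\|\sum_\nu m_\nu(D)F_\nu\Big\|_{L^r}
\le C\Big(\sum_\nu\|F_\nu\|_{L^r}^{r'}\Big)^{1/r'},
\]
where $C$ depends only on $C_0$.
\end{lemma}

\begin{proof}
Use Plancherel's theorem for $r=2$ and the triangle inequality for $r=\infty$,
and interpolate.
\end{proof}

The second lemma is the biorthogonality argument of Fefferman \cite{F} and
C\'ordoba \cite{C}.

\begin{lemma}\label{L4}
If $F_\tau\in\cS(\R^n)$ and $\supp\widehat{F_\tau}\subset V_\tau$ for
$\tau\in\cP_j$, then
\[
\Big\|\sum_\tau F_\tau\Big\|_{L^4}^4
\lesssim\int_{\R^n}\Big(\sum_\tau|F_\tau|^2\Big)^2dx .
\]
\end{lemma}

\begin{proof}
Put $\delta=2^{-j}$. Let $\zeta=\xi+\eta$ with $\xi\in V_\tau$ and
$\eta\in V_\sigma$, and put $v=\xi'-\eta'$. By \eqref{GEOM},
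\[
v\otimes v=2\zeta''-\zeta'\otimes\zeta'+O(\delta^2).
\]
If $\tilde v$ comes from another such representation of $\zeta$, then
\[
(v-\tilde v)\odot(v+\tilde v)=2(v\otimes v-\tilde v\otimes\tilde v)=O(\delta^2),
\]
and \eqref{SYM} gives $\tilde v=\pm v+O(\delta)$. Since $\xi'=(\zeta'+v)/2$ and
$\eta'=(\zeta'-v)/2$, the point $\zeta$ lies in $O(1)$ of the sets
$V_\tau+V_\sigma$. Now apply Plancherel's theorem to
$\sum_{\tau,\sigma}F_\tau F_\sigma$.
\end{proof}

\subsection{Modulated bumps}
Let $1\le p<\infty$, and fix $\omega\in\cS(\R^n)$ with $\|\omega\|_{L^p}=1$ and
$\widehat\omega$ compactly supported. The cubes $\theta\in\cP_N$ correspond to the
points $m=2^Na_\theta\in\{0,\dots,2^N-1\}^d$. We set
\[
h_{m,R}(x)=R^{-n/p}\omega(x/R)\,e^{ix\cdot\Phi(2^{-N}m)} .
\]

\begin{lemma}\label{BUMP}
We have $\|h_{m,R}\|_{L^p}=1$, and $\supp\widehat{h_{m,R}}\subset U_\theta$ for all
large $R$. For any complex numbers $c_m$,
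\[
\lim_{R\to\infty}\Big\|\sum_mc_mh_{m,R}\Big\|_{L^p(\R^n)}
=\Big\|\sum_mc_me(y\cdot\Phi(m))\Big\|_{L^p(\T^n)} .
\]
\end{lemma}

\begin{proof}
The point $\Phi(a_\theta)=A_\theta0$ is the center of $U_\theta$, which gives the
statement on the support. The function
$H(x)=|\sum_mc_me^{ix\cdot\Phi(2^{-N}m)}|^p$ is continuous and has period
$2\pi2^{N|\alpha|}$ in $x_\alpha$. Its mean value is the $p$-th power of the
right-hand side, and $\int|\omega(x)|^pH(Rx)\,dx$ tends to this mean value.
\end{proof}

\section{Sufficient conditions}

This section contains the proof of the {\it if} part of Theorem \ref{MAIN}.
Let $f_\theta\in\cS(\R^n)$, $\theta\in\cP_N$, satisfy
$\supp\widehat{f_\theta}\subset U_\theta$. For $\sigma\in\cP_i$ with $i\le N$ we put
\[
f_\sigma=\sum_{\theta\subset\sigma}f_\theta,\qquad f=\sum_{\theta\in\cP_N}f_\theta .
\]
By \eqref{NEST}, $\supp\widehat{f_\sigma}\subset U_\sigma$. For $0\le j<N$ we
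consider the averaged square function
\[
g_j=\sum_{\tau\in\cP_j}\kappa_\tau*|f_\tau|^2 .
\]
We need two lemmas. The first one estimates $g_j$. Its point is that the exponent
$\tilde p$ is larger than $2$.

\begin{lemma}\label{SQUARE}
Let $4\le p<\infty$ and $\tilde p=2p/(p-2)$. Then
\[
\|g_j\|_{L^{p/2}}\lesssim\sum_{\theta\in\cP_N}\|f_\theta\|_{L^p}^2
+\sum_{i=j}^{N-1}\Big(\sum_{\sigma\in\cP_i}\|f_\sigma\|_{L^p}^{\tilde p}
\Big)^{2/\tilde p}.
\]
\end{lemma}

\begin{proof}[\sc Proof of Lemma \ref{SQUARE}]
Put $r=p/2$, so that $r\ge2$ and $2r'=\tilde p$. Take
$\varphi\in C_c^\infty((-3,3)^d)$ with $\varphi=1$ on $[-2,2]^d$, and set
\[
\psi_N(\xi)=\varphi(2^N\xi'),\qquad
\psi_i(\xi)=\varphi(2^i\xi')-\varphi(2^{i+1}\xi')\quad(j\le i<N).
\]
Then $|\xi'|_\infty\le3\cdot2^{-i}$ on $\supp\psi_i$ for all $i$, and
$|\xi'|_\infty\ge2^{-i}$ on $\supp\psi_i$ for $i<N$. For $\tau\in\cP_j$, the
function $\sum_i\psi_i(\xi)=\varphi(2^j\xi')$ equals $1$ on $U_\tau-U_\tau$. Hence
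\begin{equation}\label{SHELLS}
g_j=\sum_{i=j}^N\psi_i(D)g_j .
\end{equation}

Fix $i$. For $\sigma,\rho\in\cP_i$, we write $\rho\sim\sigma$ if they lie in the
same cube of $\cP_j$ and $|a_\sigma-a_\rho|_\infty\le5\cdot2^{-i}$. This relation
is symmetric and reflexive, and each $\sigma$ has at most $11^d$ partners. We expand
\[
|f_\tau|^2=\sum_{\sigma,\rho\in\cP_i,\ \sigma,\rho\subset\tau}
f_\sigma\overline{f_\rho}.
\]
The Fourier transform of $f_\sigma\overline{f_\rho}$ is supported in
$U_\sigma-U_\rho$, where
$|\xi'-(a_\sigma-a_\rho)|_\infty\le2\cdot2^{-i}$. So $\psi_i(D)$ annihilates this
term unless $\rho\sim\sigma$. It follows that
\begin{equation}\label{NEIGHBOR}
\psi_i(D)g_j=\sum_{\sigma\in\cP_i}\psi_i(D)H_\sigma,\qquad
H_\sigma=\kappa_{\tau(\sigma)}*\sum_{\rho\sim\sigma}f_\sigma\overline{f_\rho},
\end{equation}
where $\tau(\sigma)\in\cP_j$ is the cube containing $\sigma$. By the inequalities
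of Young and H\"older,
\begin{equation}\label{HNORM}
\|H_\sigma\|_{L^r}\lesssim\sum_{\rho\sim\sigma}\|f_\rho\|_{L^p}^2 .
\end{equation}
For $i=N$, the triangle inequality now gives
\begin{equation}\label{LOW}
\|\psi_N(D)g_j\|_{L^r}\lesssim\sum_{\theta\in\cP_N}\|f_\theta\|_{L^p}^2 .
\end{equation}

Let $i<N$. Suppose that $\xi=\eta-\zeta$ with $\eta\in U_\sigma$,
$\zeta\in U_\rho$ and $\rho\sim\sigma$. By \eqref{GEOM}, both $\eta'$ and $\zeta'$
equal $a_\sigma+O(2^{-i})$, and
\[
\xi''=\tfrac12(\eta'+\zeta')\odot(\eta'-\zeta')+O(4^{-i})
=a_\sigma\odot\xi'+O(4^{-i}).
\]
Thus $|\xi''-a_\sigma\odot\xi'|\le C_14^{-i}$ on $\supp\widehat{H_\sigma}$, with
$C_1=C_1(d)$. Take a smooth compactly supported function $\Psi$ on the space of
symmetric matrices, equal to $1$ on the ball of radius $C_1$, and put
\[
m_\sigma(\xi)=\psi_i(\xi)\,\Psi\big(4^i(\xi''-a_\sigma\odot\xi')\big).
\]
Then $\psi_i(D)H_\sigma=m_\sigma(D)H_\sigma$.

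We check the assumptions of Lemma \ref{INCLUSION}. Each $m_\sigma$ is one fixed
$C_c^\infty$ function of $(\xi',\xi'')$ composed with an invertible linear map.
So it is the Fourier transform of a measure whose total variation does not depend
on $\sigma$ or $i$. If $\xi\in\supp m_\sigma\cap\supp m_{\tilde\sigma}$, then
\[
|(a_\sigma-a_{\tilde\sigma})\odot\xi'|\lesssim4^{-i},\qquad|\xi'|\ge2^{-i},
\]
and \eqref{SYM} gives $|a_\sigma-a_{\tilde\sigma}|\lesssim2^{-i}$. Hence the
supports have bounded overlap.

Lemma \ref{INCLUSION}, \eqref{NEIGHBOR} and \eqref{HNORM} yield
\[
\|\psi_i(D)g_j\|_{L^r}
\lesssim\Big(\sum_{\sigma\in\cP_i}\|H_\sigma\|_{L^r}^{r'}\Big)^{1/r'}
\lesssim\Big(\sum_{\sigma\in\cP_i}\|f_\sigma\|_{L^p}^{\tilde p}\Big)^{2/\tilde p}.
\]
Together with \eqref{SHELLS} and \eqref{LOW}, this proves the lemma.
\end{proof}

The second lemma interpolates between Lemma \ref{L4}, which has no loss, and a
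decoupling inequality with a higher exponent. We use Marcinkiewicz's splitting and
keep the square function in the result.

\begin{lemma}\label{INTERPOLATION}
Let $4<p<p_0<\infty$ and $1\le q_0\le p_0$. Suppose that
\begin{equation}\label{HYP}
\Big\|\sum_{\tau\in\cP_j}F_\tau\Big\|_{L^{p_0}}
\le E\Big(\sum_{\tau\in\cP_j}\|F_\tau\|_{L^{p_0}}^{q_0}\Big)^{1/q_0}
\end{equation}
whenever $F_\tau\in\cS(\R^n)$ and $\supp\widehat{F_\tau}\subset V_\tau$. Put
$b_\tau=\|f_\tau\|_{L^p}$. Then, for any numbers $w_\tau>0$,
\[
\|f\|_{L^p}^p\lesssim
E^{p_0}\Big(\sum_\tau\big(w_\tau^{p_0-p}b_\tau^p\big)^{q_0/p_0}\Big)^{p_0/q_0}
+\|g_j\|_{L^{p/2}}\sum_\tau w_\tau^{4-p}b_\tau^{p-2},
\]
where the sums are taken over those $\tau\in\cP_j$ with $b_\tau\ne0$.
\end{lemma}

\begin{proof}[\sc Proof of Lemma \ref{INTERPOLATION}]
For $\lambda>0$ we set
\[
u_{\tau,\lambda}=f_\tau{\mathbf 1}_{\{|f_\tau|\le\lambda w_\tau\}},\qquad
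v_{\tau,\lambda}=f_\tau{\mathbf 1}_{\{|f_\tau|>\lambda w_\tau\}} .
\]
These functions are bounded and rapidly decreasing. So $P_\tau u_{\tau,\lambda}$
and $P_\tau v_{\tau,\lambda}$ are Schwartz functions with Fourier support in
$V_\tau$, and their sum is $P_\tau f_\tau=f_\tau$. We write $\|f\|_{L^p}^p$ in
terms of the measures of the sets $\{|f|>2\lambda\}$ and use Chebyshev's
inequality. This gives $\|f\|_{L^p}^p\lesssim I_1+I_2$, where
\begin{align*}
I_1&=\int_0^\infty\lambda^{p-p_0-1}
\Big\|\sum_\tau P_\tau u_{\tau,\lambda}\Big\|_{L^{p_0}}^{p_0}d\lambda,\\
I_2&=\int_0^\infty\lambda^{p-5}
\Big\|\sum_\tau P_\tau v_{\tau,\lambda}\Big\|_{L^4}^4d\lambda .
\end{align*}

By Fubini's theorem,
\[
\int_0^\infty\lambda^{p-p_0-1}\|u_{\tau,\lambda}\|_{L^{p_0}}^{p_0}d\lambda
=\frac{w_\tau^{p_0-p}b_\tau^p}{p_0-p}.
\]
Hence \eqref{HYP} and Minkowski's inequality with the exponent $p_0/q_0\ge1$ give
\begin{align*}
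I_1&\lesssim E^{p_0}\int_0^\infty\lambda^{p-p_0-1}
\Big(\sum_\tau\|u_{\tau,\lambda}\|_{L^{p_0}}^{q_0}\Big)^{p_0/q_0}d\lambda\\
&\lesssim E^{p_0}
\Big(\sum_\tau\big(w_\tau^{p_0-p}b_\tau^p\big)^{q_0/p_0}\Big)^{p_0/q_0}.
\end{align*}

For $I_2$ we use Lemma \ref{L4} and \eqref{CS}. Estimating one of the two factors
by means of $|v_{\tau,\lambda}|\le|f_\tau|$, we get
\[
\Big\|\sum_\tau P_\tau v_{\tau,\lambda}\Big\|_{L^4}^4
\lesssim\int\Big(\sum_\tau\kappa_\tau*|v_{\tau,\lambda}|^2\Big)^2dx
\le\int g_j\sum_\tau\kappa_\tau*|v_{\tau,\lambda}|^2\,dx .
\]
Since
\[
\int_0^\infty\lambda^{p-5}|v_{\tau,\lambda}|^2d\lambda
=\frac{w_\tau^{4-p}|f_\tau|^{p-2}}{p-4}
\]
and $(p/2)'=p/(p-2)$, we obtain
\[
I_2\lesssim\sum_\tau w_\tau^{4-p}\int g_j\,\big(\kappa_\tau*|f_\tau|^{p-2}\big)dx
\lesssim\|g_j\|_{L^{p/2}}\sum_\tau w_\tau^{4-p}b_\tau^{p-2}.
\qedhere
\]
\end{proof}

\begin{proof}[\sc Proof of Theorem \ref{MAIN} (``if'' part)]
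By H\"older's inequality, if \eqref{DEC} holds with $\gamma=d(1/2-1/q)$ for one
$q$, then the same is true for every larger $q$.

Suppose first that $2\le p\le4$. The operator
$(F_\theta)\mapsto\sum_\theta P_\theta F_\theta$ is bounded from $\ell^2(L^2)$ to
$L^2$, because the sets $V_\theta$ have bounded overlap by \eqref{GEOM}. It is
bounded from $\ell^2(L^4)$ to $L^4$ by Lemma \ref{L4} and Minkowski's inequality.
Both bounds are uniform in $N$. Interpolation gives \eqref{DEC} with $q=2$ and
$\gamma=0$, which is enough.

Now let $4<p<p_0$, where $p_0=p_{d,k}$. It suffices to treat two cases:
\begin{enumerate}
\item[(a)] $d=1$ and $2<q<\infty$, where we put $q_0=2$;
\item[(b)] $d\ge2$ and $q=p$, where we put $q_0=p_0$.
\end{enumerate}
Let $D_N$ be the best constant in \eqref{DEC} with $\gamma=d(1/2-1/q)$ for a given
$N$, and let $B_N=\max_{0\le i\le N}D_i$. We have $D_0=1$, and
$D_N\le2^{Nd/2}$ by the triangle inequality and H\"older's inequality.
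We must show that $B_N$ is bounded.

Let $j\ge1$ be an integer to be fixed later, and put $L=2^{jd}$. Let $N>j$, write
$B=B_N$, and normalize the functions $f_\theta$ so that
\[
2^{Nd(1/2-1/q)}\Big(\sum_{\theta\in\cP_N}\|f_\theta\|_{L^p}^q\Big)^{1/q}=1 .
\]
Then $\sum_\theta\|f_\theta\|_{L^p}^2\le1$.

Let $\sigma\in\cP_i$. Replacing $\widehat{f_\theta}$ by
$\widehat{f_\theta}\circ A_\sigma$ multiplies all $L^p$ norms by the same factor.
So \eqref{NEST} gives
\[
\|f_\sigma\|_{L^p}\le D_{N-i}\,2^{(N-i)d(1/2-1/q)}
\Big(\sum_{\theta\subset\sigma}\|f_\theta\|_{L^p}^q\Big)^{1/q}.
\]
We sum the $q$-th powers over $\sigma$. Using H\"older's inequality if $u<q$, and
$\ell^q\subset\ell^u$ if $u\ge q$, we obtain
\begin{equation}\label{INDUCTION}
\Big(\sum_{\sigma\in\cP_i}\|f_\sigma\|_{L^p}^u\Big)^{1/u}
\le B\,2^{-id(1/2-1/\min(u,q))}\qquad(2\le u<\infty).
\end{equation}
Put $\eta=1-2/\min(\tilde p,q)$, which is positive. Lemma \ref{SQUARE} and
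\eqref{INDUCTION} with $u=\tilde p$ give
\begin{equation}\label{GAIN}
\|g_j\|_{L^{p/2}}\lesssim1+B^2\sum_{i\ge j}2^{-id\eta}\lesssim1+L^{-\eta}B^2 .
\end{equation}

By Theorem \ref{KNOWN} and Remark \ref{DILATE}, the assumption \eqref{HYP} holds
with $E=C_\varepsilon L^{1/2-1/q_0+\varepsilon}$ for every $\varepsilon>0$. We apply
Lemma \ref{INTERPOLATION} with weights depending on a parameter $\Lambda\ge1$.

In case (a) we take $w_\tau=b_\tau/(\Lambda B)$. Since
$\sum_\tau b_\tau^2\le B^2$ by \eqref{INDUCTION}, we have
\[
\Big(\sum_\tau\big(w_\tau^{p_0-p}b_\tau^p\big)^{2/p_0}\Big)^{p_0/2}
\le\Lambda^{p-p_0}B^p,\qquad
\sum_\tau w_\tau^{4-p}b_\tau^{p-2}\le\Lambda^{p-4}B^{p-2}.
\]
In case (b) we take $w_\tau=\Lambda^{-1}L^{-1/2}$. By \eqref{INDUCTION} we have
$\sum_\tau b_\tau^u\le B^uL^{1-u/2}$ for $u=p$ and $u=p-2$. Hence
\[
\sum_\tau w_\tau^{p_0-p}b_\tau^p\le L^{1-p_0/2}\Lambda^{p-p_0}B^p,\qquad
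\sum_\tau w_\tau^{4-p}b_\tau^{p-2}\le\Lambda^{p-4}B^{p-2}.
\]
In both cases, we insert \eqref{GAIN} and take the supremum over all normalized
families $(f_\theta)$. The result is
\[
D_N^p\le C_\varepsilon L^{\varepsilon p_0}\Lambda^{p-p_0}B_N^p
+C\Lambda^{p-4}\big(B_N^{p-2}+L^{-\eta}B_N^p\big).
\]

We now choose
\[
\Lambda=L^{\eta/(2(p-4))},\qquad
\varepsilon=\frac{\eta(p_0-p)}{8p_0(p-4)} .
\]
Then $L^{\varepsilon p_0}\Lambda^{p-p_0}=L^{-3\varepsilon p_0}$ and
$\Lambda^{p-4}=L^{\eta/2}$. So there are constants $C_2,c>0$, independent of $j$
and $N$, such that
\[
D_N^p\le C_2L^{-c}B_N^p+C_2L^{\eta/2}B_N^{p-2}\qquad(N>j).
\]
Fix $j$ so large that $C_2L^{-c}\le1/2$.

For an arbitrary $N$, take $i\le N$ with $D_i=B_N$. Then $B_i=B_N$. If $i\le j$,
then $B_N\le L^{1/2}$. If $i>j$, the last inequality with $i$ in place of $N$ gives
\[
B_N^p\le\tfrac12B_N^p+C_2L^{\eta/2}B_N^{p-2},
\]
and so $B_N^2\le2C_2L^{\eta/2}$. Thus $B_N$ is bounded independently of $N$.
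\end{proof}

\section{Necessary conditions}

The rest of Theorem \ref{MAIN} follows from the next lemma. As in
\cite[Section 4]{KS}, we move modulated bumps far apart so that their $L^p$ norms
can be computed separately. The resulting exponents are the known lower bounds for
Parsell--Vinogradov systems (see \cite{PPW}, \cite{GZ}).

\begin{lemma}\label{NECESSARY}
Let $1\le p<\infty$ and $1\le q\le\infty$. If \eqref{DEC} holds, then
\[
\gamma+\frac dq\ge\frac d2\qquad\text{and}\qquad
\gamma+\frac dq\ge j+\frac{d-j-K_j}p\quad(0\le j\le d).
\]
\end{lemma}

\begin{proof}[\sc Proof of Lemma \ref{NECESSARY}]
Put $X=2^N$, and write $m=(\mu,\nu)\in\Z^j\times\Z^{d-j}$ for
$m\in\{0,\dots,X-1\}^d$. We test \eqref{DEC} with the functions
$h_{(\mu,\nu),R}(x-x_\nu)$. Its right-hand side is then $CX^{\gamma+d/q}$.
We let the mutual distances of the points $x_\nu$ tend to infinity, and then let
$R\to\infty$. By Lemma \ref{BUMP},
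\begin{equation}\label{SLICES}
\sum_\nu\int_{\T^n}\Big|\sum_\mu e(y\cdot\Phi(\mu,\nu))\Big|^pdy
\lesssim X^{p(\gamma+d/q)} .
\end{equation}

For $j=0$ each integral equals $1$. Let $j\ge1$. For fixed $\nu$, we can write
\[
y\cdot\Phi(\mu,\nu)=z_0(y)+\sum_{1\le|\beta|\le k}z_\beta(y)\mu^\beta .
\]
The map $y\mapsto(z_\beta(y))_{1\le|\beta|\le k}$ is a homomorphism of tori. It is
onto, as we see by taking $y_\alpha=0$ whenever $t^\alpha$ involves one of the last
$d-j$ variables. So it preserves the Haar measure.

If $|z_\beta|\le cX^{-|\beta|}$ for all $\beta\ne0$, with a small constant $c$, then
the sum over $\mu$ has absolute value at least $X^j/2$. This happens on a set of
measure $\approx X^{-K_j}$. Hence the left-hand side of \eqref{SLICES} is
$\gtrsim X^{d-j+jp-K_j}$, and the second assertion follows as $N\to\infty$.

If $p\le2$, the first assertion follows from the second with $j=0$. If $p\ge2$, it
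follows from \eqref{SLICES} with $j=d$, whose left-hand side is at least
$X^{dp/2}$ by H\"older's inequality and Parseval's identity.
\end{proof}

\begin{proof}[\sc Proof of Theorem \ref{MAIN} (``only if'' part)]
Lemma \ref{NECESSARY} excludes $\gamma<d(1/2-1/q)$. If \eqref{DEC} holds with
$\gamma=d(1/2-1/q)$, the same lemma gives
\[
p(2j-d)\le2(K_j+j-d)\qquad(0\le j\le d).
\]
The case $j=0$ means $p\ge2$, and the cases $j>d/2$ mean $p\le p_{d,k}$.
\end{proof}

\section{Applications}

\subsection{Mean values of exponential sums}
Theorem \ref{MAIN} has the following periodic form.

\begin{corollary}\label{DISCRETE}
Let $2\le p<p_{d,k}$, and let $q$ be as in Theorem \ref{MAIN}. Then
\[
\Big\|\sum_{m\in\{1,\dots,X\}^d}c_me(y\cdot\Phi(m))\Big\|_{L^p(\T^n)}
\lesssim X^{d(1/2-1/q)}\|\{c_m\}\|_{\ell^q}
\]
for all integers $X\ge1$ and all complex numbers $c_m$.
\end{corollary}

\begin{proof}
Take $N$ with $2^{N-1}\le X<2^N$. Apply Theorem \ref{MAIN} to the functions
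$c_mh_{m,R}$, and use Lemma \ref{BUMP}.
\end{proof}

\begin{proof}[\sc Proof of Theorem \ref{VMVT}]
Let $I_s$ denote the integral. Parseval's identity gives $I_1=X^d$. For $s\ge1$,
the upper bound is Corollary \ref{DISCRETE} with $c_m=1$ and $q=\infty$, and the
lower bound is $I_s\ge I_1^s$. For $s<1$, H\"older's inequality gives
$I_s\le I_1^s$ and $I_1^{2-s}\le I_sI_2^{1-s}$. Since $p_{d,k}>4$, we already know
that $I_2\lesssim X^{2d}$. Hence $I_s\gtrsim X^{sd}$.
\end{proof}

For $d=1$ we may take $q$ close to $2$. The loss for a set of integers then
depends only on its density.

\begin{corollary}\label{DENSE}
Let $k\ge2$, $1\le s<k(k+1)/2$ and $\varepsilon>0$. Then every nonempty set
$\Omega\subset\{1,\dots,X\}$ satisfies
\[
\int_{\T^k}\Big|\sum_{m\in\Omega}e(y_1m+\dots+y_km^k)\Big|^{2s}dy
\le C_{s,k,\varepsilon}\Big(\frac X{\#\Omega}\Big)^\varepsilon(\#\Omega)^s .
\]
\end{corollary}

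\begin{proof}
Apply Corollary \ref{DISCRETE} to the characteristic function of $\Omega$, with
$p=2s$ and with $q>2$ so close to $2$ that $s(1-2/q)\le\varepsilon$.
\end{proof}

\subsection{Almost everywhere growth of Weyl sums}
Chen--Shparlinski \cite{CS} showed that almost all Weyl sums of degree $k$ and
length $X$ are $O(X^{1/2}(\log X)^{3/2+\varepsilon})$. A moment bound with a loss
$X^\varepsilon$ is too weak to affect the logarithm, but Corollary \ref{DISCRETE}
is not.

\begin{corollary}\label{AE}
Let $k\ge2$, $\beta>1/(k(k+1))$ and $|c_m|\le1$ for all $m\ge1$. Then, for almost
every $y\in\T^k$,
\[
\sum_{m=1}^Xc_me(y_1m+\dots+y_km^k)=O\big(X^{1/2}(\log X)^\beta\big)
\qquad(X\to\infty).
\]
\end{corollary}

\begin{proof}
Choose $p$ with $2<p<k(k+1)$ and $\beta p>1$. Let $S_I(y)$ be the corresponding
sum over an interval $I$ of positive integers. An integer translation of $m$
multiplies the sum by a unimodular factor and changes $y$ by a measure preserving
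map of $\T^k$. So Corollary \ref{DISCRETE} gives
$\|S_I\|_{L^p}\lesssim(\#I)^{1/2}$ for every $I$.

For $X\le2^N$, the interval $(0,X]$ is a disjoint union of dyadic subintervals of
$(0,2^N]$ with different lengths. There are $2^{N-i}$ dyadic subintervals of
length $2^i$. Hence
\[
\Big\|\max_{X\le2^N}|S_{(0,X]}|\Big\|_{L^p}
\lesssim\sum_{i=0}^N2^{(N-i)/p}2^{i/2}\lesssim2^{N/2}.
\]
The maximum therefore exceeds $2^{N/2}N^\beta$ only on a set of measure
$O(N^{-\beta p})$, and the Borel--Cantelli lemma completes the proof.
\end{proof}

For $k=2$ and $c_m=1$, Corollary \ref{AE} is due to Fedotov--Klopp \cite{FK}, who
also showed that the exponent $1/6$ cannot be lowered.

\begin{remark}
For $k\ge3$, three questions are not answered here. The first is the critical
exponent $s=k(k+1)/2$, since Lemma \ref{INTERPOLATION} requires $p<p_0$. The second
is the case $q=2$ of Theorem \ref{MAIN} in the full subcritical range, since the
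saving $\eta$ in \eqref{GAIN} vanishes there. The third is the asymptotic formula
$J_{s,k}(X)\sim s!\,X^s$ for integers $k+1<s<k(k+1)/2$, since Theorem \ref{VMVT}
gives only the order of magnitude.
\end{remark}

\end{document}
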